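\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\inj}{\mathrm{inj}}

\begin{document}
\title[Ricci flow on collapsed manifolds]{Pseudolocality and strong uniqueness of the Ricci flow on collapsed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53E20; Secondary 58J35, 53C23.}
\keywords{Ricci flow, pseudolocality, strong uniqueness, collapsing, heat kernel, local entropy.}

\begin{abstract}
We show that a local curvature bound persists along any complete Ricci flow for a time proportional to the injectivity radius, rather than to its square. This is the optimal dependence on collapsing in Perelman's local curvature estimate. We then prove, in all dimensions, that the complete Ricci flow from a collapsed metric of bounded curvature is unique in two cases: when the injectivity radius is not integrable at infinity, and when the collapse is arbitrarily fast but has no singular fibres. No curvature bound is assumed on the flow.
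\end{abstract}
\maketitle

\section{Introduction and main results}

This paper concerns Ricci flows whose initial metrics are collapsed. By a \emph{complete Ricci flow} we mean a smooth solution of
\[
\partial_tg=-2\Ric
\]
on $M\times[0,T]$, where $M$ is a connected $n$-manifold and every $g(t)$ is complete. Nothing is assumed about its curvature. If $g_0$ is complete with bounded curvature, Shi \cite{Shi} constructed a solution of bounded curvature with $g(0)=g_0$. Chen and Zhu \cite{CZ} proved that it is the only complete solution of bounded curvature. Following B.-L. Chen \cite{Chen}, we say that \emph{strong uniqueness holds for $g_0$} if every complete Ricci flow starting from $g_0$ agrees with Shi's solution for as long as the latter has bounded curvature. The problem, going back to \cite{Chen}, is whether this is always so.

Chen proved it for surfaces and for $3$-manifolds of nonnegative sectional curvature. Topping \cite{Top15} treated arbitrary metrics on surfaces, and Lee \cite{Lee} proved uniqueness among flows with $|\Rm|\le A/t$. Recently Huang and Peng \cite{HP1,HP2} extended Perelman's pseudolocality theorem to all complete Ricci flows. They deduced strong uniqueness for uniformly noncollapsed initial data, including $\mathbb R^n$, and for flat metrics. They also proved strong uniqueness for the Chern--Ricci flow \cite{HP3}.

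For a metric of bounded curvature, pseudolocality gives uniqueness when the injectivity radius is bounded below on $M$ or on a covering space. The reason for this restriction is quantitative. Near a point of injectivity radius $\iota$, the estimates of Perelman \cite[Theorem 10.3]{Per}, Lu \cite{Lu} and Huang--Peng apply at the scale $\iota$, and so control the flow for a time of order $\iota^2$. Our first result gives the correct order.

\begin{theorem}\label{Main1}
There are constants $c(n),C(n)>0$ with the following property. Let $g(t)$, $t\in[0,T]$, be a complete Ricci flow on $M^n$. Suppose that at time $0$,
\[
|\Rm|\le K\quad\text{and}\quad\inj\ge\iota\quad\text{on }B_0(p,L),
\]
where $K>0$ and $0<\iota\le\min\{L,K^{-1/2}\}$. Then
\[
|\Rm|(p,t)\le K+C(K^2t+L^{-2})\qquad\text{for }0\le t\le\min\{T,\,c\,\iota L,\,c/K\}.
\]
\end{theorem}

In particular, if $|\Rm|\le r^{-2}$ on $B_0(p,r)$ and this ball has volume at least $vr^n$, then $|\Rm|(p,t)\le Cr^{-2}$ for $t\le c\,vr^2$. To our knowledge this is new even on closed manifolds. An example of Topping \cite{Top10} shows that it is optimal.

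\begin{example}
Close a flat cylinder of length $2$ and radius $\varepsilon$ with two caps of size $\varepsilon$, and let $p$ lie on the middle circle. Here $K=L=1$ and $\iota=\pi\varepsilon$. The area is about $4\pi\varepsilon$ and decreases at the rate $8\pi$. So the surface shrinks to a round point at a time close to $\varepsilon/2$. Products with $\mathbb R^{n-2}$ give examples in all dimensions.
\end{example}

Theorem \ref{Main1} says that high curvature travels with speed at most $C/\iota$. Our first application is that it cannot arrive from infinity if the collapse is slow.

\begin{theorem}\label{Main2}
Let $(M,g_0)$ be complete with bounded curvature, let $o\in M$, and put $\iota(r)=\min\{1,\inf_{B(o,r)}\inj\}$. If
\[
\int_0^\infty\iota(r)\,dr=\infty,
\]
then strong uniqueness holds for $g_0$.
\end{theorem}

In a cusp this integral converges, and high curvature can indeed arrive from infinity: Topping \cite{Top12} constructed contracting cusps, which become complete for $t>0$ once a point is added. Any uniqueness proof must therefore use that the topology does not change at $t=0$.

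We say that $(M,g_0)$ \emph{collapses regularly} if for every $\varepsilon>0$ there are $r\in(0,\varepsilon)$ and $\delta>0$ with the following property. Whenever $\inj(p)<\delta$, the ball $B(p,r)$ is $\varepsilon r$-close, in the pointed Gromov--Hausdorff distance, to a ball of radius $r$ in some $\mathbb R^k$.

\begin{theorem}\label{Main3}
If $(M,g_0)$ is complete, has bounded curvature and collapses regularly, then strong uniqueness holds for $g_0$.
\end{theorem}

\begin{corollary}\label{Limits}
Let $(M,g_0)$ be complete with bounded curvature. Suppose that the pointed limits of sequences $(M,g_0,p_j)$ with $\inj(p_j)\to0$ are Riemannian manifolds of uniformly bounded geometry. Then strong uniqueness holds for $g_0$. This applies to any metric which consists, outside a compact set, of finitely many real or complex hyperbolic cusps.
\end{corollary}

\begin{example}
Give $\mathbb R^4$ a metric equal to $dr^2+g_{S^2}+e^{-2r}\eta^2$ for large $r$, where $\eta$ is the connection form of the Hopf fibration $S^3\to S^2$. It has bounded curvature and finite volume. The manifold and its end are simply connected, so no covering of either removes the collapse. The only collapsed limit is $\mathbb R\times S^2$, and Corollary \ref{Limits} applies.
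\end{example}

\begin{remark}
We do not settle strong uniqueness for all metrics of bounded curvature. The case not covered is that of an integrable $\iota(r)$ together with a collapse that is not regular.
\end{remark}

Our scheme loosely resembles the work of J.-Y. Wu and P. Wu \cite{WW} on $L^1$-uniqueness for the weighted heat equation. Having no Li--Yau inequality, they prove a local estimate by integral methods. They then use stochastic completeness and the short-time concentration of the heat kernel to show that nothing enters from infinity. Here the local integral estimate is an entropy inequality, a version of those in \cite{Per,Wang,HP2}. We prove it in full because we need it on incomplete covering spaces. The concentration inequality is of the kind found in \cite{HN,Bam}. The new step is to use it to control topology: it shows that short loops cannot become contractible in the region of space-time that the heat flow keeps near them.

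Section \ref{sec2} contains the estimates for the heat semigroup and the entropy. Section \ref{sec3} derives local curvature estimates and Theorem \ref{Main1}. Theorems \ref{Main2} and \ref{Main3} are proved in Sections \ref{sec4} and \ref{sec5}. The appendix constructs an exhaustion function.

\section{Heat semigroup and entropy inequalities}\label{sec2}

We write $\Box=\partial_t-\Delta$ and $\Box^*=-\partial_t-\Delta+R$, where $R$ is the scalar curvature. Two known estimates will be used repeatedly. In both, the ball is assumed to be relatively compact.
\begin{enumerate}
\item[(CGT)] If $|\Rm|\le s^{-2}$ on $B(x,s)$ and this ball has volume at least $vs^n$, then $\inj\ge c(n)vs$ on $B(x,s/2)$ \cite{CGT}.
\item[(Ch)] If a Ricci flow satisfies $|\Rm|\le s^{-2}$ on $B_0(x,s)$ at time $0$, and $|\Rm|\le A/t$ on $B_0(x,s)\times(0,T]$, then $|\Rm|(x,t)\le C(n,A)s^{-2}$ on $[0,T]$ \cite[Corollary 3.2]{Chen}.
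\end{enumerate}
By (CGT), in bounded curvature a lower bound for $\inj$ changes only by a constant factor when one moves a bounded distance or passes to a uniformly equivalent metric.

The first lemma is proved in the appendix.

\begin{lemma}\label{exh}
On a complete Ricci flow there is a smooth proper function $\varrho:M\times[0,T]\to[0,\infty)$ with $|\nabla\varrho|\le1$ and $\Box\varrho\ge0$.
\end{lemma}

Comparison with small multiples of $\varrho$ gives the maximum principle for bounded subsolutions of $\Box$. Hence every bounded smooth $\varphi$ is the initial value of a unique bounded solution $P_t\varphi$, obtained by exhaustion. In particular $P_t1=1$, and $P_t\varphi(x)$ is the integral of $\varphi$ against a probability measure.

\begin{lemma}\label{var}
On a complete Ricci flow, every $\varphi\in C_0^\infty(M)$ satisfies
\[
|\nabla P_t\varphi|^2\le P_t|\nabla\varphi|^2,\qquad P_t\varphi^2-(P_t\varphi)^2\le2tP_t|\nabla\varphi|^2,
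\]
where $|\nabla\varphi|$ is taken at time $0$.
\end{lemma}

\begin{proof}
Let $\chi=P_t\varphi$. Then $\Box\chi^2=-2|\nabla\chi|^2$ and $\Box|\nabla\chi|^2=-2|\nabla^2\chi|^2$. For $\psi=1-\eta\varrho$ with $\eta>0$, it follows that
\[
\Box\big(\psi^2|\nabla\chi|^2+3\eta^2\chi^2\big)\le0\quad\text{on }\{\psi>0\}.
\]
Apply the maximum principle on the compact set $\{\psi\ge0\}$ and let $\eta\to0$. This shows that $|\nabla\chi|^2$ is bounded. It is a subsolution, so the first inequality holds. Then $P_t\varphi^2-\chi^2-2tP_t|\nabla\varphi|^2$ is a bounded subsolution with zero initial value, which gives the second.
\end{proof}

\begin{lemma}\label{conc}
Let $\varphi_j\in C_0^\infty(M)$ be a locally finite family of nonnegative functions, at most $m$ of which are nonzero at any point. Suppose $\sum\varphi_j^2=1$ and $\sum|\nabla\varphi_j|^2\le G^2$ at time $0$. Put $\chi_j=P_t\varphi_j$ and $\kappa=1/(8\sqrt m)$. If $4G^2t\le\kappa^2$, then at each point $(x,t)$:
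\begin{enumerate}
\item[(i)] $\chi_j\ge4\kappa$ for some $j$;
\item[(ii)] if $\chi_i>\kappa$ and $\chi_j\ge\kappa/2$, then the supports of $\varphi_i$ and $\varphi_j$ meet.
\end{enumerate}
\end{lemma}

\begin{proof}
Summing the second inequality of Lemma \ref{var} gives $\sum\chi_j^2\ge1-2G^2t\ge1/2$. Since $\sum\chi_j\le\sqrt m$, we get (i). If $\varphi_i\varphi_j=0$, then $\chi_i\chi_j$ is minus the covariance of $\varphi_i$ and $\varphi_j$. By Cauchy--Schwarz and Lemma \ref{var} it is at most $2G^2t\le\kappa^2/2$. This gives (ii).
\end{proof}

For an open set $\Omega$ in a Riemannian manifold, let $\mu(\Omega,\tau)$ be the infimum of
\[
\mathcal W(w,\tau)=\int\big(\tau(4|\nabla w|^2+Rw^2)-w^2\log w^2\big)-\frac n2\log(4\pi\tau)-n
\]
over $w\in C_0^\infty(\Omega)$ with $\int w^2=1$. The next lemma is standard.

\begin{lemma}\label{init}
For every $\delta>0$ there is $\eta(n,\delta)>0$ such that the following holds. Suppose that for each $y\in\Omega$ the ball $B(y,s)$ is relatively compact, $|\Rm|\le s^{-2}$ on it, and $\inj(y)\ge s$. Then $\mu(\Omega,\tau)\ge-\delta$ for all $\tau\le\eta s^2$.
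\end{lemma}

\begin{proof}
Scale so that $s=1$. Cover $\Omega$ with bounded multiplicity by balls of radius $\eta^{1/4}$. Choose subordinate functions $\phi_i$ with $\sum\phi_i^2=1$ and $\sum|\nabla\phi_i|^2\le C\eta^{-1/2}$ on $\Omega$. Put $p_i=\int\phi_i^2w^2$ and $w_i=\phi_iw/\sqrt{p_i}$. Jensen's inequality gives $\int w^2\phi_i^2\log\phi_i^2\ge p_i\log p_i$, and therefore
\[
\mathcal W(w,\tau)\ge\sum p_i\mathcal W(w_i,\tau)-C\tau\eta^{-1/2}.
\]
Each ball has harmonic coordinates with $|g_{ab}-\delta_{ab}|\le C\eta^{1/4}$ and $|\partial g_{ab}|\le C$ \cite{JK}. Apply the Euclidean logarithmic Sobolev inequality to $w_i(\det g)^{1/4}$, with parameter $(1-C'\eta^{1/4})\tau$ for a large $C'(n)$. This gives $\mathcal W(w_i,\tau)\ge-C\eta^{1/4}$.
\end{proof}

By a \emph{region} $X$ we mean an open subset of a covering space of an open subset of $M\times[0,T]$. It inherits the time function, the metrics on the time slices and the operator $\partial_t$. The integral curves of $\partial_t$ are its \emph{worldlines}. A \emph{cut-off} on $X$ is a smooth function $\sigma$ such that
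\[
\{\sigma\ge0\}\text{ is compact},\qquad|\nabla\sigma|\le1,\qquad\Box\sigma\le0.
\]
A subscript $t$ on a set denotes its slice at time $t$.

\begin{proposition}\label{mono}
Let $\sigma$ be a cut-off on a region $X$. Let $t_1\in(0,T]$, $\tau_1>0$ and $\tau_0=\tau_1+t_1$. If $\lambda\ge\sqrt{44\tau_0}$, then
\[
\mu(\{\sigma>\lambda\}_{t_1},\tau_1)\ge\mu(\{\sigma>0\}_0,\tau_0)-105\,\tau_0\lambda^{-2}.
\]
\end{proposition}

\begin{proof}
Let $\Omega=\{\sigma>0,\ t\le t_1\}$, $\tau=\tau_0-t$ and $V=22\sigma^{-2}$. We kill the heat flow at the rate $V$, so that it never reaches the boundary. Note that
\begin{equation}\label{sig}
\Box\sigma^{-2}\ge-6\sigma^{-4}.
\end{equation}
Fix $w\in C_0^\infty(\{\sigma>\lambda\}_{t_1})$ with $\int w^2=1$. In this proof, constants may depend on all of these data.

\emph{Step 1}. Exhaust $\Omega$ by finite unions of smooth product cylinders stacked in time. Solving Dirichlet problems on them and taking the increasing limit produces minimal nonnegative solutions on $\Omega$. Let $h$ be the minimal solution of
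\[
(\Box+V)h=0,\qquad h|_{t=0}=1.
\]
Then $0\le h\le1$. For $a>0$, \eqref{sig} shows that $1-(22t+a)\sigma^{-2}$ is a subsolution. Its positive part has compact support in $\Omega$. Hence $h\ge1-22t\sigma^{-2}$, and $h\ge1/2$ on the support of $w$.

Let $u_0$ be the minimal solution of $(\Box^*+V)u_0=0$ with $u_0=w^2/h$ at time $t_1$. Put $b=e^{-At}\sigma^5$ and $s=(\Box^*+V)b$. Then $s$ is $\sigma^3$ times a smooth function on $X$. Since $22>5\cdot4+1$, we have $s\ge e^{-At}\sigma^3$ on $\Omega$ if $A$ is large. Thus $u_0\le Cb$.

For $\epsilon\in(0,1)$ let $u=u_0+\epsilon b$. Then
\[
(\Box^*+V)u=\epsilon s,\qquad\epsilon b\le u\le Cb.
\]
Parabolic estimates on cylinders of radius comparable to $\sigma$ give
\[
|\partial_t^k\nabla^ju|\le C\sigma^{5-j-2k},\qquad|\partial_t^k\nabla^jh|\le C\sigma^{-j-2k}.
\]
So the functions differentiated in time below, and the vector fields to which the divergence theorem is applied, extend by zero to be $C^1$ with compact support. There are no boundary terms.

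\emph{Step 2}. Write $u=(4\pi\tau)^{-n/2}e^{-f}$ and set
\begin{align*}
v&=\big(\tau(2\Delta f-|\nabla f|^2+R+V)+f-n\big)u\\
&=\tau\Big(-2\Delta u+\frac{|\nabla u|^2}u+(R+V)u\Big)-u\Big(\log u+n+\frac n2\log4\pi\tau\Big).
\end{align*}
We claim that
\begin{equation}\label{perel}
(\Box^*+V)v=-2\tau\Big|\Ric+\nabla^2f-\frac g{2\tau}\Big|^2u+(2V-\tau\Box V)u+\epsilon E,
\end{equation}
where
\begin{align*}
E={}&\tau\Big(-2\Delta s+\frac{2\langle\nabla u,\nabla s\rangle}u-\frac{s|\nabla u|^2}{u^2}+(R+V)s\Big)\\
&-s\Big(\log u+n+1+\frac n2\log4\pi\tau\Big).
\end{align*}
Without $V$ and $s$ this is Perelman's identity \cite[Proposition 9.1]{Per}. The potential adds $V$ to $\partial_\tau f$, which contributes $\big(\tau(2\Delta V-2\langle\nabla f,\nabla V\rangle)+V\big)u$. The term $\tau Vu$ in $v$ contributes $\big(V+\tau(\partial_\tau V-\Delta V+2\langle\nabla f,\nabla V\rangle)\big)u$. These add up to $(2V-\tau\Box V)u$. The source contributes the linearization of $v$ in the direction $\epsilon s$, which is $\epsilon E$.

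The two terms of $E$ containing $\nabla u$ sum to at most $\tau|\nabla s|^2/s$. Together with $u\ge\epsilon b$, this gives $E\le C(1+|\log\epsilon|)$ with $C$ independent of $\epsilon$.

Let $I(t)=\int hv$. Then $I'=-\int h(\Box^*+V)v$. By \eqref{sig} and \eqref{perel}, as $\epsilon\to0$,
\begin{equation}\label{Iineq}
I(t_1)\ge I(0)-\int_0^{t_1}\!\!\int\big(132\tau_0\sigma^{-4}+44\sigma^{-2}\big)u-o(1).
\end{equation}

\emph{Step 3}. Let $J(t)=\int\sigma^{-2}u$. By \eqref{sig},
\[
J'=\int u(\Box+V)\sigma^{-2}-\epsilon\int s\sigma^{-2}\ge16\int\sigma^{-4}u-C\epsilon.
\]
Also $J(t_1)\le2\lambda^{-2}+C\epsilon$. So the double integral in \eqref{Iineq} is at most $(17\tau_0+88t_1)\lambda^{-2}+o(1)$.

\emph{Step 4}. Since $\frac d{dt}\int hu=-\epsilon\int hs$, the mass of $u$ at time $0$ tends to $1$. At that time $h=1$ and $V\ge0$, and $\sqrt u$ is a limit of compactly supported test functions. Hence
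\[
\liminf_{\epsilon\to0}I(0)\ge\mu(\{\sigma>0\}_0,\tau_0).
\]
At time $t_1$ we integrate $-2h\Delta u$ by parts and use $|\nabla u|^2/u\le|\nabla u_0|^2/u_0+\epsilon|\nabla b|^2/b$. Since $hu_0=w^2$ and $h\le1$,
\[
2\langle\nabla h,\nabla u_0\rangle+\frac{h|\nabla u_0|^2}{u_0}\le4|\nabla w|^2,\qquad-hu_0\log u_0\le-w^2\log w^2.
\]
Therefore $\limsup I(t_1)\le\mathcal W(w,\tau_1)+22\tau_1\lambda^{-2}$. Inserting these bounds in \eqref{Iineq} proves the proposition.
\end{proof}

\section{Local curvature estimates}\label{sec3}

In this section we turn Proposition \ref{mono} into curvature bounds and prove Theorem \ref{Main1}. A point $(x,t)$ of a region is called \emph{$a$-regular} if the closed ball $\overline B_t(x,a)$ is compact, the worldlines through it extend back to time $t-a^2\ge0$, and $|\Rm|\le a^{-2}$ along them on $[t-a^2,t]$.

\begin{lemma}\label{time}
Let $(x,t)$ be $a$-regular, and suppose $|\nabla\sigma|\le1$ and $\Box\sigma\le0$. Then $\sigma(x,t')\ge\sigma(x,t)-C(n)a$ for $t'\in[t-a^2,t]$.
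\end{lemma}

\begin{proof}
The metrics $g(t')$ are uniformly equivalent on the ball. Let $\phi=(1-d_t(x,\cdot)/a)_+$, and let $m(t')$ be the average of $\sigma(\cdot,t')$ with respect to $\phi\,dv_{g(t')}$. Then $|\sigma-m|\le Ca$ on the ball. By volume comparison,
\[
m'\int\phi\le\int|\nabla\sigma||\nabla\phi|+\int|R||\sigma-m|\phi\le\frac Ca\int\phi.
\]
Integrating in time proves the lemma.
\end{proof}

The next proof follows Perelman's point-picking argument \cite[\S10]{Per}, in the entropy form of Wang \cite{Wang}.

\begin{proposition}\label{core}
There are $\delta,\theta\in(0,1)$ and $L_0\ge1$, depending only on $n$, with the following property. Let $\sigma$ be a cut-off on a region, and suppose $\mu(\{\sigma>0\}_0,\tau)\ge-\delta$ for all $\tau\le2T$. Then every point with $\sigma\ge L_0\sqrt T$ and $t>0$ is $\theta\sqrt t$-regular.
\end{proposition}

\begin{proof}
Otherwise there is, for each large integer $i$, a counterexample with $\delta=1/i$, $\theta=i^{-3}$ and $L_0=i$. Let $a(z)$ be the supremum of the $a$ for which $z$ is $a$-regular. We start from a point $z_0$, at time $t_0$, with $a(z_0)\le i^{-3}\sqrt{t_0}$ and $\sigma(z_0)\ge i\sqrt T$.

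Given $z_k$, put $a=a(z_k)$. The closed ball of radius $ia$ about $z_k$ lies in $\{\sigma>0\}$ and so is compact. Follow each worldline through it backwards, in $16i^2$ steps of length $a^2/16$. If a step starts at a point $y$ with $a(y)\ge a/2$, it can be completed with $|\Rm|\le16a^{-2}$. By Lemma \ref{time}, $\sigma$ drops by at most $Ca$ during that step.

If some step starts at a point with $a(y)<a/2$, take the first such point on its worldline as $z_{k+1}$ and repeat. The radii decrease geometrically. So the total loss in $\sigma$ is at most $C\sqrt T/i$, and all times stay above $t_0/2$. The function $a(\cdot)$ is bounded below on the compact set $\{\sigma\ge0,\ t\ge t_0/2\}$, so the process stops.

Rescale so that $a=1$ at the last point. We obtain a Ricci flow on a ball of radius $i$ times $[-i^2,0]$, with $|\Rm|\le16$. Before rescaling, this set lies in $\{\sigma>i\sqrt T/2\}$. By Proposition \ref{mono}, its slices have $\mu\ge-1/i-C/i^2$ for all rescaled $\tau\le i^6$. In particular the unit ball has volume bounded below \cite[\S4]{Per}. By Hamilton's compactness theorem \cite{Ham}, a subsequence converges to a complete ancient flow of bounded curvature with $\mu\ge0$ at all times and scales.

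On such a flow, the entropy of a conjugate heat kernel is nonpositive and obeys Perelman's formula \cite{CTY}. It therefore vanishes, and $\Ric+\nabla^2f=g/2\tau$ for all $\tau>0$. A shrinking soliton whose curvature stays bounded as $\tau\to0$ is flat. So the last point is $2$-regular for large $i$, contradicting $a=1$.
\end{proof}

From now on $\delta_n$ denotes the constant $\delta$ of Proposition \ref{core}.

\begin{corollary}\label{cal}
There are $A(n)$ and $L_1(n)$ with the following property. On a complete Ricci flow, let $\chi$ be a bounded solution of $\Box\chi=0$ with $|\nabla\chi|\le1$. Let $U\supset\{\chi\ge0\}$ be open in $M\times[0,T]$. Let $\widetilde U$ be either $U$ or the union of the universal covers of its components. Suppose that the part of $\widetilde U_0$ lying over $\{\chi>0\}$ has $\mu\ge-\delta_n$ for all $\tau\le2T$. If $\chi(x,t_0)\ge L_1\sqrt T$ for some $t_0$, then
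\[
|\Rm|(x,t)\le A/t,\qquad|\chi(x,t)-\chi(x,0)|\le A\sqrt t\qquad\text{for all }t\in(0,T].
\]
\end{corollary}

\begin{proof}
Let $z\in\widetilde U$ be a point with $t>0$ and $\chi(z)\ge4L_0\sqrt T$. We work over the component of $U$ below $z$. For $\eta>0$, the set $\{\chi\ge\eta\varrho\}$ meets this component in a compact set. Let $O$ be a relatively compact neighborhood of that set in the component, and let $X$ be the preimage of $O$.

There is a smooth function $\vartheta\ge0$ on $X$, proper over compact subsets of $O$, with $|\nabla\vartheta|+|\Box\vartheta|\le C'$. Indeed, the deck group is countable, so it has a proper subadditive length function $|\cdot|$. Choose $\phi\ge0$ with compact support whose translates sum to $1$ over $\overline O$, and put $\vartheta=\sum_\gamma|\gamma|\,\phi\circ\gamma^{-1}$.

Take $\eta$ small and then $\eta'$ small. The function
\[
\sigma=\tfrac12\big(\chi-\eta\varrho-\eta'(\vartheta+C't)\big)
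\]
is a cut-off on $X$ with $\sigma(z)\ge L_0\sqrt T$. By Proposition \ref{core}, $z$ is $\theta\sqrt t$-regular.

Lemma \ref{time}, applied to $\pm\chi$, now bounds the change of $\chi$ along the worldline on $[(1-\theta^2)t,t]$ by $C\sqrt t$. Iterate and sum the geometric series. We find $A\ge\theta^{-2}$ such that both conclusions hold on $(0,t]$ whenever $\chi(x,t)\ge(4L_0+A)\sqrt T$.

Put $L_1=4L_0+4A$. The hypothesis gives $\chi(x,0)\ge(4L_0+3A)\sqrt T$. Then $\chi(x,t)$ can never equal $(4L_0+A)\sqrt T$, since it would differ from $\chi(x,0)$ by more than $A\sqrt t$. So it stays above this level on $[0,T]$.
\end{proof}

We recover the following noncollapsed estimate, which also follows from \cite{HP2} and \cite{Chen}.

\begin{corollary}\label{step}
For $v>0$ there are $c_1,C_1>0$, depending only on $n$ and $v$, such that the following holds on a complete Ricci flow. If at time $t_0$ the ball $B(x,1)$ has $|\Rm|\le3$ and volume at least $v$, then $|\Rm|(x,t)\le C_1$ for $t_0\le t\le\min\{T,t_0+c_1\}$.
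\end{corollary}

\begin{proof}
Assume $t_0=0$. Choose a smooth $1$-Lipschitz $\varphi\ge0$, supported in $B_0(x,1/2)$, with $\varphi\ge1/8$ on $B_0(x,1/4)$. By (CGT) and Lemmas \ref{var} and \ref{init}, Corollary \ref{cal} applies on $[0,c_1]$ to $\chi=P_t\varphi$ and the trivial covering. It gives $|\Rm|\le A/t$ on $B_0(x,1/4)$. Now use (Ch).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main1}]
Scale so that $\iota=1$. Then $K\le1\le L$. Choose $v(n)>0$ so that balls of radius $1/2$ with $|\Rm|\le1$ and injectivity radius at least $1$ at the center have volume at least $2^{n/2}v$. Let $c_1$ and $C_1\ge3$ be given by Corollary \ref{step}. If $L\le8$, that corollary proves the theorem, so assume $L\ge8$.

We will fix a large $\Lambda(n)$ and then a small $c(n)\le1/(4\Lambda)$. Until then, $C$ denotes dimensional constants independent of both. Put
\begin{gather*}
D=d_t(p,\cdot),\qquad s(t)=L-2-\Lambda t,\qquad T'=\min\{T,cL,c/K\},\\
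\Omega=\{D\le s(t),\ t\le T'\}.
\end{gather*}
Then $s\ge L/2$, and $\Omega$ is compact (see the appendix). Let $t^*\le T'$ be maximal such that $|\Rm|\le2C_1$ on $\Omega\cap\{t\le t^*\}$. The following steps take place in this set.

\emph{Step 1}. Minimizing geodesics from $p$ to points of $\Omega_t$ stay in $\Omega_t$. By the second variation formula, $\int\Ric(\gamma',\gamma')\le C$ along them, and $\Box D\ge-C$ in the barrier sense where $D\ge1$ \cite[Lemma 8.3]{Per}. So $D$ grows at a rate at most $C$ backwards along worldlines. If $\Lambda$ is large, backward worldlines stay in $\Omega$, and for $(x,t)\in\Omega$ and $t'\le t$,
\begin{equation}\label{front}
s(t')-D(x,t')\ge\Lambda(t-t')/2.
\end{equation}

\emph{Step 2}. Where $\Rm\ne0$ we have $\Box|\Rm|\le C_2|\Rm|^2$. Let $k(t)=K+4C_2K^2t$. For small $c$ we have $k\le2K$ and $k'\ge C_2k^2$. Fix a smooth nondecreasing function $\phi$ that is constant on $[0,1]$, equals the identity on $[2,\infty)$, and satisfies $D\le\phi(D)\le D+2$. We claim that
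\begin{equation}\label{barrier}
|\Rm|<k+E,\qquad\text{where }E=2C_1e^{\phi(D)-s}.
\end{equation}
This holds at $t=0$ and where $D=s$. At a first point of equality,
\[
\Box|\Rm|\le C_2(k^2+4C_1E),\qquad\Box(k+E)\ge C_2k^2+(\Lambda-C)E,
\]
the second in the barrier sense. For large $\Lambda$ this contradicts the maximum principle.

\emph{Step 3}. By \eqref{front} and \eqref{barrier}, for $(x,t)\in\Omega$,
\[
\int_0^t|\Rm|(x,t')\,dt'\le2c+C/\Lambda.
\]
Hence $\frac12g(0)\le g(t)\le2g(0)$ on $\Omega$ if $\Lambda$ is large and $c$ is small.

Let $(x,t)\in\Omega$. Then $x\in B_0(p,L-2)$. If $t\le c_1$, Corollary \ref{step} at time $0$ gives $|\Rm|(x,t)\le C_1$.

If $t>c_1$, put $t'=t-c_1$. By \eqref{front}, $s-D\ge\Lambda c_1/2-1$ on $B_{t'}(x,1)$. For large $\Lambda$ this ball lies in $\Omega$, and \eqref{barrier} gives $|\Rm|\le3$ on it. It contains $B_0(x,1/2)$, so its volume at time $t'$ is at least $v$. Corollary \ref{step} at time $t'$ again gives $|\Rm|(x,t)\le C_1$.

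We have improved the bound $2C_1$ to $C_1$, so $t^*=T'$ by compactness. At $p$, \eqref{barrier} gives $|\Rm|\le K+4C_2K^2t+Ce^{-L/2}$, which proves the theorem.
\end{proof}

\section{Strong uniqueness under slow collapse}\label{sec4}

We apply Theorem \ref{Main1} on a decreasing sequence of balls, starting from far away.

\begin{proof}[Proof of Theorem \ref{Main2}]
Scale so that $|\Rm(g_0)|\le1$, and let $g(t)$ be a complete Ricci flow from $g_0$. Let $T_0(n)$ be small, and restrict to $t\le\min\{T,T_0\}$. In particular, we arrange that $\frac12g_0\le g(t)\le2g_0$ along any worldline on which $|\Rm|\le2$. Put $L_j=4^j$. Since $\iota$ is nonincreasing, the hypothesis gives
\begin{equation}\label{div}
\sum_jL_j\,\iota(L_j)=\infty.
\end{equation}

Suppose that $|\Rm|\le K_j$ on $B_0(o,L_j)\times[0,t_j]$, where $1\le K_j\le2$. For $x\in B_0(o,L_{j-1})$, the ball $B_{t_j}(x,2L_{j-1})$ lies in $B_0(o,L_j)$. By (CGT), $g(t_j)$ has injectivity radius at least $c\,\iota(L_j)$ on $B_{t_j}(x,L_{j-1})$. Apply Theorem \ref{Main1} at $x$, starting from time $t_j$. We get $|\Rm|\le K_{j-1}$ on $B_0(o,L_{j-1})\times[0,t_{j-1}]$, where
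\begin{align*}
t_{j-1}&=\min\{T,\ T_0,\ t_j+c'(n)L_j\iota(L_j)\},\\
K_{j-1}&=K_j+C\big(4(t_{j-1}-t_j)+L_{j-1}^{-2}\big).
\end{align*}

Fix a large $j_0$. Start at an index $J>j_0$ with $t_J=0$ and $K_J=1$, and descend to $j_0$. The total increase of $K_j$ is at most $4CT_0+C\sum_{j\ge j_0}L_j^{-2}\le1$, so the condition $K_j\le2$ is preserved. By \eqref{div} we can take $J$ so large that $t_{j_0}=\min\{T,T_0\}$. Letting $j_0\to\infty$, we obtain $|\Rm|\le2$ on $M\times[0,\min\{T,T_0\}]$. By \cite{CZ}, $g(t)$ is Shi's solution on this interval.

Finally, suppose the two flows agree up to a time $t_0$ and Shi's solution has bounded curvature on $[0,t_0]$. Then $g(t_0)$ is uniformly equivalent to $g_0$. By (CGT) it satisfies the hypothesis of the theorem, so the flows continue to agree beyond $t_0$.
\end{proof}

\section{Strong uniqueness under regular collapse}\label{sec5}

In this section $\bar g$ is a complete metric with $|\Rm|\le1$ which collapses regularly. Balls, geodesics and injectivity radii refer to $\bar g$ unless we say otherwise. We use two facts from collapsing theory.

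\begin{enumerate}
\item[(I)] There is $\rho(n)\in(0,1)$ such that no nonconstant geodesic loop of length less than $\rho$ based at $q$ is contractible in $B(q,\rho)$. Indeed, by \cite[Theorem 1.3]{CFG} a ball of definite size about $q$ has a covering that is noncollapsed for a uniformly equivalent metric, and (CGT) applies to this covering.
\item[(II)] There are $\varepsilon(n),\eta(n)>0$ as follows. Suppose $r<\varepsilon$ and $B(q,r)$ is $\varepsilon r$-close to a ball of radius $r$ in $\mathbb R^k$. Put $\ell=\eta r$. Then there is a submersion $\pi:B(q,10\ell)\to\mathbb R^k$ with $\pi(q)=0$ and $\big||\pi|-d(q,\cdot)\big|\le\ell/4$. This is the local fibration theorem \cite{Fuk,Yam}; $\pi$ is obtained by smoothing $k$ almost orthogonal distance functions.
\end{enumerate}

\begin{lemma}\label{loops}
There are $\ell\in(0,\rho/7)$ and $\delta>0$ such that, whenever $\inj(q)<\delta$:
\begin{enumerate}
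\item[(a)] every loop at $q$ in $B(q,3\ell)$ is homotopic in $B(q,5\ell)$, with fixed base point, to a loop in $B(q,\ell)$;
\item[(b)] every loop in $B(q,3\ell)$ that is contractible in $B(q,6\ell)$ is contractible in $B(q,5\ell)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Regular collapse provides $\ell$ and $\delta$ for which (II) applies whenever $\inj(q)<\delta$. The map $\pi$ is a proper submersion over the ball of radius $9\ell$, hence a trivial bundle there. So the inclusions between the sets $O(s)=\{|\pi|<s\}$, $0<s\le9\ell$, are homotopy equivalences. Both statements follow from
\[
O(\ell/2)\subset B(q,\ell),\quad B(q,3\ell)\subset O(4\ell)\subset B(q,5\ell),\quad B(q,6\ell)\subset O(7\ell).\qedhere
\]
\end{proof}

\begin{proposition}\label{bounded}
Let $g(t)$ be a complete Ricci flow such that $g(0)$ has bounded curvature and is uniformly equivalent to $\bar g$. Then $g(t)$ has bounded curvature on some interval $[0,T_1]$ with $T_1>0$.
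\end{proposition}

\begin{proof}
Let $r=\ell/4$, and let $\{p_j\}$ be a maximal $r/2$-separated set. Choose functions $\varphi_j$ as in Lemma \ref{conc}, supported in $B(p_j,r)$. Let $\chi_j=P_t\varphi_j$ and
\[
U_j=\{\chi_j>\kappa\}\subset M\times[0,T_1].
\]
The time $T_1$ will be decreased finitely many times, independently of $j$. By Lemma \ref{var}, $|\nabla\chi_j|\le G$. By Lemma \ref{conc}, the sets $\{\chi_j\ge4\kappa\}$ cover $M\times[0,T_1]$, and
\begin{equation}\label{near}
\chi_i>\kappa\text{ and }\chi_j\ge\kappa/2\text{ at one point}\quad\Longrightarrow\quad d(p_i,p_j)<2r.
\end{equation}
Choose $\delta_1>0$ so that $\inj\ge\delta_1$ within distance $1$ of any point where $\inj\ge\delta$. Call $j$ \emph{thick} if $\inj(p_j)\ge\delta_1$, and \emph{thin} otherwise.

\emph{Step 1}. Let $j$ be thick. Then $g(0)$ has a uniform lower bound for its injectivity radius on $B(p_j,r)$. By Lemma \ref{init}, for small $T_1$ Corollary \ref{cal} applies to $(\chi_j-\kappa/4)/G$ and the trivial covering. It gives $|\Rm|\le A/t$ on $U_j$, and also
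\begin{equation}\label{pin}
\chi_j\ge\kappa/2\text{ along every worldline that meets }U_j.
\end{equation}

\emph{Step 2}. Let $i$ be thin. We prove the following.

\smallskip
\textbf{Claim}. \emph{A loop $\gamma$ in the time $0$ slice of $U_i$ which is contractible in $U_i$ is contractible in $B(p_i,6\ell)$.}
\smallskip

Let $Q=[0,1]^2$, and let $y\mapsto(x(y),t(y))$ be a map $Q\to U_i$ that equals $\gamma$ on $\partial Q$. Push it down along worldlines by setting
\[
H(y,s)=(x(y),s\,t(y)),\qquad0\le s\le1.
\]
This is where we use that the flow lives on the product $M\times[0,T]$. Divide $Q\times[0,1]$ into small cubes, each mapped by $H$ into one set $U_m$.

To each vertex $w=(y,s)$ we assign a point $z(w)\in M$:
\begin{itemize}
\item if $s=0$ or $y\in\partial Q$, let $z(w)=x(y)$;
\item at the other vertices with $s=1$, let $z(w)=p_i$;
\item at the remaining vertices, let $z(w)=p_j$ for any $j$ with $H(w)\in U_j$.
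\end{itemize}
If a cube is mapped into $U_m$, then \eqref{near} gives $d(z(w),p_m)<2r$ at its vertices. So the points assigned to one cube are less than $\ell$ apart.

All these points have $\inj<\delta$. Suppose instead that $\inj(z(w))\ge\delta$, and take $m$ as above. Then $m$ is thick. The worldline of $x(y)$ meets both $U_m$ and $U_i$, so \eqref{pin} and \eqref{near} give $d(p_m,p_i)<2r$. Then $d(z(w),p_i)<1$, and $i$ is thick, a contradiction. Thus Lemma \ref{loops} applies at every $z(w)$.

Orient the edges of the grid on $Q$, and choose one corner of each square. At each level $s$ we construct paths joining the points $z(w)$ along the horizontal edges, with three properties:
\begin{itemize}
\item each path lies in the ball of radius $2\ell$ about its initial point;
\item the loop around each square is contractible in $B(q,5\ell)$, where $q$ is the point assigned to the chosen corner;
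\item the paths along $\partial Q$ form $\gamma$.
\end{itemize}
At level $0$, use the map $y\mapsto x(y)$.

To pass to the next level, keep the paths along $\partial Q$. Join $z(y,s)$ to the point above it by a minimizing geodesic $\beta_y$, which is constant for $y\in\partial Q$. Let $e$ be the path along any other edge, from $y$ to $y'$, and let $q$ be the new point over $y$. The path $\beta_y^{-1}e\,\beta_{y'}$ starts at $q$ and lies in $B(q,3\ell)$. Close it with a minimizing geodesic and apply (a). This shows that it is homotopic in $B(q,5\ell)$, with fixed ends, to a path in $B(q,\ell)$. We take this as the new path.

Now let $q$ be the new point at the chosen corner of a square. The new loop around this square lies in $B(q,3\ell)$. In $B(q,6\ell)$ it is homotopic to the old loop, and the old loop is contractible there. By (b), the new loop is contractible in $B(q,5\ell)$. This completes the induction.

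At level $1$ all the points $z(w)$ lie in $B(p_i,r)$. Filling in the squares contracts $\gamma$ in $B(p_i,6\ell)$. The claim is proved.

\emph{Step 3}. Let $i$ be thin, and let $\widetilde U$ be the union of the universal covers of the components of $U_i$. Let $\tilde x\in\widetilde U_0$ lie over a point $x$ with $\varphi_i(x)>2\kappa$. There is a uniform $s_0\in(0,\rho)$ such that $\varphi_i>\kappa$ on $B(x,s_0)$.

A nonconstant geodesic loop at $\tilde x$ of length less than $s_0$ would project to a geodesic loop at $x$ that is contractible in $U_i$. By the claim it would be contractible in $B(p_i,6\ell)\subset B(x,\rho)$, contrary to (I). So the lift of $\bar g$ has injectivity radius at least $s_0/2$ at $\tilde x$. By (CGT), the lift of $g(0)$ also has a uniform lower bound there.

By Lemma \ref{init}, for small $T_1$ Corollary \ref{cal} applies to $(\chi_i-2\kappa)/G$ and the covering $\widetilde U$. It gives $|\Rm|\le A/t$ on $\{\chi_i\ge4\kappa\}$.

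Together with Step 1, this shows $|\Rm|\le A/t$ on $M\times(0,T_1]$. By (Ch) the curvature is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main3}]
Let $\bar g$ be a multiple of $g_0$ with $|\Rm|\le1$. Suppose a complete Ricci flow agrees with Shi's solution up to a time $t_0\ge0$, and the latter has bounded curvature on $[0,t_0]$. Then $g(t_0)$ is uniformly equivalent to $\bar g$. By Proposition \ref{bounded} and \cite{CZ}, the flows continue to agree beyond $t_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Limits}]
Given $\varepsilon$, choose $r<\varepsilon$ so that all $r$-balls in all the limit manifolds are $\varepsilon r/2$-close to Euclidean balls. If no $\delta$ worked for this $r$, Gromov's compactness theorem would produce a limit violating this choice. So the collapse is regular. In the case of cusps, the only collapsed limit is $\mathbb R$.
\end{proof}

\section{Appendix}

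Here we prove Lemma \ref{exh}, by smoothing the distance function in the manner of Greene and Wu \cite{GW}. We may assume that $M$ is noncompact.

Fix $o\in M$ and put $D(x,t)=d_t(o,x)$. As $t\to t_0$, the metrics $g(t)$ converge uniformly on the compact ball $\overline B_{t_0}(o,a+1)$. So this ball contains $B_t(o,a)$ for $t$ near $t_0$. It follows that $D$ is continuous and proper on $M\times[0,T]$. In particular $\Ric\le k$ on $\{D\le1\}$ for some $k\ge0$.

Let $z=(x,t)$ with $D(z)\ge1$, and let $\gamma(s)$ be a unit speed minimizing geodesic from $o$ to $x$. For $y$ near $x$, extend $\exp_x^{-1}y$ to a parallel field along $\gamma$, multiply it by $\min\{s,1\}$, and deform $\gamma$ by the exponential map. Let $D_z(y,t')$ be the $g(t')$-length of the resulting curve. Then $D_z\ge D$, with equality at $z$. As in \cite[Lemma 8.3]{Per}, the variation formulas give, at $z$,
\[
|\nabla D_z|=1,\qquad\Box D_z=-(n-1)-\int_0^1(1-s^2)\Ric(\gamma',\gamma')\,ds\ge-(n-1)-k.
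\]

For $z$ in a compact set these geodesics form a compact family. So the functions $D_z$ have locally uniform $C^3$ bounds. Fix an auxiliary complete Riemannian distance $\hat d$ on $M\times[0,T]$. There are small positive continuous functions $e(z)$ and $r(z)$ such that
\[
D_z^*=D_z+e(z)\,\hat d(z,\cdot)^2
\]
is smooth on the $\hat d$-ball $N_z$ of radius $r(z)$ and satisfies there
\[
D\le D_z^*\le D+1,\qquad|\nabla D_z^*|\le2,\qquad\Box D_z^*\ge-n-k.
\]
Outside the concentric ball of half the radius, $D_z^*\ge D+e(z)r(z)^2/4$.

Choose a sufficiently dense, locally finite set of centers $z$. Then on $\{D\ge2\}$ each $D_z^*$ exceeds the minimum of the family by a definite amount near $\partial N_z$. Hence a regularized minimum of the family is smooth on $\{D>2\}$ and stays within a bounded distance of $D$. A regularized minimum is concave and nondecreasing in its arguments, and its partial derivatives sum to $1$. It therefore inherits the two differential inequalities.

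Cut this function off inside the compact set $\{D\le3\}$. We get a smooth proper function with $|\nabla\cdot|$ bounded and $\Box$ bounded below. Dividing by a constant, and adding a constant and a multiple of $t$, gives $\varrho$. \qed

\end{document}
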